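\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ps}{\mathrm{ps}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
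\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\fs}{fsupp}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}

\title[Automorphic points without the Taylor--Wiles hypothesis]{Automorphic points in polarized deformation rings without the Taylor--Wiles hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Allen proved that every component of a polarized Galois deformation space contains an automorphic point, assuming a potentially diagonalizable or ordinary automorphic lift, adequate residual image, and unobstructedness at $p$. We show that, under a parity condition, all three assumptions can be dropped once the local components away from $p$ are fixed: a single automorphic point then forces the automorphic points to be Zariski dense. The residual representation only has to be absolutely irreducible. After a solvable base change, neither the parity condition nor the choice of local components is needed.
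\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The automorphic lifts of a polarized mod $p$ Galois representation are expected to be Zariski dense in its deformation space. The infinite fern of Gouv\^ea and Mazur \cite{GM} shows that their closure is large. It was extended to dimension three by Chenevier \cite{Che}, and to all dimensions by Hellmann--Margerin--Schraen \cite{HMS} and Hernandez--Schraen \cite{HS}. The fern says nothing about a component that has no automorphic point to start from. Such components were ruled out by B\"ockle \cite{Boc} for modular forms and by Allen \cite{All19} in any dimension, under hypotheses which it is our purpose to remove.

Let $F$ be a CM field with maximal totally real subfield $F^+$. Let $S$ be a finite set of finite places of $F^+$ that contains those above $p$ and those ramified in $F$. Let $\cO$ be the ring of integers of a finite extension $E/\Q_p$, with residue field $\F$. Fix a continuous absolutely irreducible
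\[ \rhobar : G_{F,S} \longrightarrow \GL_n(\F), \qquad n\ge 2, \]
arising from a regular algebraic conjugate self dual cuspidal (RACSDC) automorphic representation $\pi$ of $\GL_n(\A_F)$. Let $R^{\pol}$ be the universal ring for deformations with $\rho^c\cong\rho^\vee\otimes\epsilon^{1-n}$. A $\Qbar_p$-point of $\Spec R^{\pol}$ is \emph{automorphic} if it comes from a RACSDC representation. As in \cite[Theorem 1]{All19}, \emph{we assume throughout that $p\nmid 2n$ and that the places of $F^+$ above $p$ split in $F$.}

Allen shows that each irreducible component of $\Spec R^{\pol}$ has an automorphic point when
\begin{enumerate}
\item[(a)] $\pi$ is ordinary, or its Galois representation is potentially diagonalizable above $p$;
\item[(b)] $\rhobar(G_{F(\zeta_p)})$ is adequate and $\zeta_p\notin F$;
\item[(c)] $\Hom_{G_v}(\rhobar,\rhobar(1))=0$ for all $v|p$.
\end{enumerate}
None of (a), (b), (c) is assumed below. Let $\Sigma$ be the set of places in $S$ not above $p$, and let $R_v$ be the local polarized lifting ring at $v$ (see \S\ref{sec:local}). We will refer to the condition
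\begin{equation}\tag{$*$}
n\not\equiv 2 \pmod 4 \quad\text{or}\quad [F^+:\Q]\text{ is even},
\end{equation}
which also appears in \cite{HMS}. It says that there is a definite unitary group of rank $n$ that is quasi-split at all finite places.

\begin{mainthm}\label{A}
Assume $(*)$, and that $\Spec R_v$ is geometrically irreducible for each $v\in\Sigma$. If $\Spec R^{\pol}$ contains one automorphic point, then every irreducible component of $\Spec R^{\pol}$ contains one, and the automorphic points of level prime to $p$ are Zariski dense.

Moreover, $R^{\pol}$ is then an $\cO$-flat, reduced, complete intersection ring of dimension $1+\frac{n(n+1)}{2}[F^+:\Q]$, and it is isomorphic to a big Hecke algebra.
\end{mainthm}

The condition on $R_v$ is vacuous if $\Sigma=\emptyset$, and holds if the local problem at $v$ is unobstructed. The theorem allows any behaviour of $\rhobar$ at $p$. It allows $p<n$ and $\zeta_p\in F$, and $\rhobar$ may be induced from a subfield of $F(\zeta_p)$. For general $\Sigma$ we prove the following. Put $R_\Sigma=\widehat{\otimes}_{v\in\Sigma}R_v$.

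\begin{mainthm}\label{B}
Assume $(*)$, and let $\cZ$ be an irreducible component of $\Spec R_\Sigma$. If the preimage of $\cZ$ in $\Spec R^{\pol}$ contains one automorphic point, then it is equidimensional of dimension $1+\frac{n(n+1)}{2}[F^+:\Q]$, and the automorphic points of level prime to $p$ are Zariski dense in it.
\end{mainthm}

If we allow a base change, only the standing assumptions remain.

\begin{mainthm}\label{C}
There is a solvable CM extension $L/F$, with $\rhobar|_{G_L}$ absolutely irreducible, and a finite set $S_L$ of places of $L^+$ containing those above $S$, with the following property. The whole image of $\Spec R^{\pol}$ in the polarized deformation space of $\rhobar|_{G_{L,S_L}}$ lies in the Zariski closure of the automorphic points of level prime to $p$.
\end{mainthm}

For $n=3$, Theorem \ref{A} gives new cases of Chenevier's conjecture on density in the rigid generic fibre (Corollary \ref{cor:fern}).

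One would like the conclusion of Theorem \ref{A} over $F$ itself for every $\Sigma$ and without $(*)$. We do not prove this. Under $(*)$, Theorem \ref{B} reduces it to raising and lowering the level away from $p$. That problem is solved when (a) and (b) hold (Remark \ref{rmk:level}), so under $(*)$ our results contain Allen's Theorem 1. When $(*)$ fails we obtain only Theorem \ref{C}.

\subsection*{Strategy}
Without (a) and (b) we have no small $R=\T$ theorem to quote. We follow instead the plan of Skinner and Wiles \cite{SW}, which Thorne \cite{Tho15} adapted to ordinary families for $\GL_n$ and Pan \cite{Pan} to completed cohomology for $\GL_2$. Deformation space is connected in codimension one. It therefore suffices to show that automorphy passes across any divisor of the big Hecke algebra $\T$, and we do this by patching at the generic point of the divisor.

Two things are needed there: completed homology $M$ must have a nonzero fibre, and the Galois representation must have large image. The first is not automatic, because $M$ is not finitely generated over $\T$. For $\GL_2(\Q_p)$ Pan obtains it from the $p$-adic Langlands correspondence. We deduce both from a bound on the Gelfand--Kirillov dimension of the fibre of $M$ over the closed point of the local \emph{pseudo}deformation ring. Gee and Newton \cite{GN} showed the relevance of such bounds to big $R=\T$ theorems. To prove the bound we combine infinitesimal characters in families \cite{DPS} with the method of Casimir symbols that Sorgdrager \cite{Sor} introduced for Banach representations of $\GL_2$.

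Our Taylor--Wiles primes have Frobenius elements that are regular semisimple only generically, as in \cite{NT}. The patched module thus has no useful finiteness. It is, however, a big Cohen--Macaulay module, and an argument from Hochster's theory of solid modules \cite{Hoc} shows that this is enough.

\subsection*{Outline}
In \S\ref{sec:alg} we collect the commutative algebra, and in \S\ref{sec:def} the deformation theory. In \S\ref{sec:hom} we prove the dimension bound and deduce largeness of Galois images. The patching is done in \S\ref{sec:patch}, and the main theorems are proved in \S\ref{sec:main}.

\section*{Notation and Conventions}

We fix $\iota:\Qbar_p\cong\mathbb C$ and a uniformizer $\varpi$ of $\cO$, and we enlarge $E$ when convenient. Normalizations are those of \cite{All19}. For a place $v$ of $F^+$, $G_v$ is a decomposition group. For $v|p$ we choose a place of $F$ above $v$ and write $F_v$ for the common completion. Length is denoted by $\ell$. We put
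\[ d=[F^+:\Q],\qquad h=n^2d,\qquad \delta=\tfrac{n(n-1)}{2}d,\qquad D=h-\delta=\tfrac{n(n+1)}{2}d. \]
Except in the final proof of Theorem \ref{C}, we assume $(*)$. It implies $nd>2$.

\section{Irreducible components}\label{sec:alg}

\subsection{Supports of large modules}
For an arbitrary module $\cM$ over a complete Noetherian local ring $B$, define its \emph{formal support} $\fs\cM\subseteq\Spec B$ to be the zero set of the ideal $\mathfrak j(\cM)=\bigcap_j\Ann(\cM/\fm_B^j\cM)$. The next lemma is a form of Hochster's criterion for solidity \cite{Hoc}.

\begin{lem}\label{lem:solid}
Suppose $\dim B\le r$. Let $a_1,\dots,a_r\in\fm_B$ be a regular sequence on $\cM$ such that $\cM/(a_1,\dots,a_r)\cM$ is nonzero and killed by a power of $\fm_B$. Then:
\begin{enumerate}
\item $\dim B=r$, and $\fs\cM$ is a union of $r$-dimensional irreducible components of $\Spec B$;
\item $\cM$ has a finitely generated quotient with annihilator $\mathfrak j(\cM)$;
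\item $\fs(\cM/I\cM)=\fs\cM\cap V(I)$ for every ideal $I$.
\end{enumerate}
\end{lem}

\begin{proof}
The local cohomology of $\cM$ along $(a_1,\dots,a_r)$ is concentrated in degree $r$, where it is the increasing union of the modules $\cM/(a_1^j,\dots,a_r^j)\cM$. This union is $\fm_B$-power torsion, so it equals $H^r_{\fm_B}(\cM)$. It is nonzero and has annihilator $\mathfrak j(\cM)$. In particular $\dim B=r$, and so $H^r_{\fm_B}(\cM)=\cM\otimes_BH^r_{\fm_B}(B)$.

Its Matlis dual is therefore $\Hom_B(\cM,\omega)$, where $\omega=H^r_{\fm_B}(B)^\vee$ is finitely generated and has only $r$-dimensional associated primes. The sum of the images of all maps $\cM\to\omega$ has annihilator $\mathfrak j(\cM)$, and is the sum of finitely many of them. The image $N$ of the resulting map $\cM\to\omega^k$ gives (1) and (2). In (3) the inclusion $\subseteq$ is clear, and the other follows by considering the quotient $N/IN$.
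\end{proof}

\subsection{Connectedness and smoothness}
We use Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2} in the following form.

\begin{thm}\label{thm:conn}
Let $X$ be cut out by $b$ nonunits in the spectrum of a complete Noetherian local domain of dimension $a$. Every irreducible component of $X$ has dimension at least $a-b$. If the components are divided into two nonempty sets, then some member of the first meets some member of the second in dimension at least $a-b-1$.
\end{thm}

\begin{lem}\label{lem:jac}
Let $\cN$ be a complete Noetherian local ring and $\fp$ a prime of $\cN[[x]]=\cN[[x_1,\dots,x_k]]$. Let $f_1,\dots,f_l\in\fp$ be such that $(\partial f_i/\partial x_j)$ has rank $l$ modulo $\fp$. Let $C$ be the completed local ring of $\cN[[x]]/(f_1,\dots,f_l)$ at $\fp$. Then $C$ is flat over $\cN$, and
\[ \dim C\le\dim\cN+k-l-\dim\cN[[x]]/\fp. \]
If $\cN$ is normal, then $C$ is a domain.
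\end{lem}

\begin{proof}
By excellence, $\cN\to\cN[[x]]$ is flat with regular fibres. The derivations $\partial/\partial x_j$ act on the local rings of these fibres. Hence the $f_i$ are part of a regular system of parameters in the fibre at every prime between $(f_1,\dots,f_l)$ and $\fp$. It follows that they form a regular sequence in $\cN[[x]]_\fp$, and that the quotient is flat over $\cN$ with regular fibres. If $\cN$ is normal, so is this excellent local ring, and so is its completion.
\end{proof}

\section{Deformation theory}\label{sec:def}

Extend $\rhobar$ to $\rbar:G_{F^+,S}\to\mathcal G_n(\F)$, where $\mathcal G_n$ is the group of \cite{CHT}. Then $R^{\pol}$ classifies deformations of $\rbar$ whose multiplier is the totally odd extension of $\epsilon^{1-n}$ to $G_{F^+}$ \cite[\S2.2]{All19}. All lifts are taken with this multiplier.

\subsection{Local rings}\label{sec:local}
For $v\in S$, let $R_v$ be the universal lifting ring of $\rbar|_{G_v}$. If $v$ splits in $F$, it is the lifting ring of $\rhobar|_{G_v}$. For $v|p$, let $R_v^{\ps}$ be the pseudodeformation ring of $\rhobar|_{G_v}$. Put $R^{\ps}=\widehat\otimes_{v|p}R_v^{\ps}$, with maximal ideal $\fm^{\ps}$. We need the following known results.

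\begin{prop}\label{prop:local}
\begin{enumerate}
\item If $v\nmid p$, every irreducible component of $\Spec R_v$ of generic characteristic $0$ has dimension $1+n^2$ \cite[Theorem A]{BG}.
\item If $v|p$, the irreducible components of $\Spec R_v$ are the loci $\Spec R_v^\psi$ where the determinant restricts to a given character $\psi$ of $\mu_{p^\infty}(F_v)$. Each $R_v^\psi$ is $\cO$-flat of dimension $1+n^2+n^2[F_v:\Q_p]$, and $R_v^\psi/\varpi$ is geometrically normal \cite[\S1]{BIP}.
\item An automorphic point maps to a regular point of $\Spec R_v$ for every $v\in S$, since genericity makes the local $H^2$ vanish \cite[\S1]{All16}.
\item For a local field of degree $e$ over $\Q_p$, the pseudodeformation ring of an $m$-dimensional residual representation has dimension $em^2+1$ modulo $\varpi$ \cite{BJ}. If $p\nmid m$, twisting shows that fixing the determinant lowers this to $e(m^2-1)$.
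\item For each $\tau:F_v\to E$ there is a monic polynomial of degree $n$ over the ring of functions on $(\Spf R_v^{\ps})^{\mathrm{rig}}$ whose roots at each point are the $\tau$-Hodge--Tate--Sen weights \cite{DPS,PQ}.
\end{enumerate}
\end{prop}

Let $R^{\loc}$ be the maximal reduced $\cO$-flat quotient of $\widehat\otimes_{v\in S}R_v$. By (1) and (2), $\dim R^{\loc}\le 1+n^2|S|+h$.

\subsection{Global rings}\label{sec:global}
Let $\Gamma$ be the largest abelian pro-$p$ quotient of $G_{F,S}$ on which $c$ acts by $-1$. It has $\Z_p$-rank $d$. Let $\Psi$ be its tautological character. Since $p\nmid 2n$, twisting gives $R^{\pol}=R^0\hot\cO[[\Gamma]]$, where $R^0$ is a quotient with fixed determinant. We represent the universal deformation by $r^0\otimes\Psi$, with $r^0$ defined over $R^0$. This makes $R^{\pol}$ an algebra over each $R_v$.

\begin{lem}\label{lem:pres}
There is a presentation $R^{\pol}\cong R_\Sigma[[x_1,\dots,x_a]]/(f_1,\dots,f_b)$ with $a-b=D-n^2|\Sigma|$.
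\end{lem}

\begin{proof}
The deformation ring framed at $\Sigma$ is a power series ring over $R^{\pol}$ in $n^2|\Sigma|$ variables. Its generators and relations over $R_\Sigma$ are counted by $H^1$ and $H^2$ of the usual cone comparing global cohomology with the framed local cohomology at $\Sigma$ (see \cite[\S2.2]{CHT} and \cite[\S4]{BG}). The $H^3$ of this cone is the cokernel of
\[ H^2(G_{F^+,S},\ad\rbar)\longrightarrow\bigoplus_{v\in\Sigma}H^2(G_v,\ad\rbar). \]
It vanishes by Poitou--Tate duality, because $\Sigma$ omits the places above $p$. The Euler characteristic formulas and oddness then give $\dim H^1-\dim H^2=D$. Now set the framing variables equal to zero.
\end{proof}

\section{Completed homology}\label{sec:hom}

\subsection{Setup}\label{sec:setup}
Let $G/F^+$ be a unitary group of rank $n$ for $F/F^+$ that is compact at infinity and quasi-split at all finite places. RACSDC representations descend to $G$. Conversely, an automorphic representation of $G$ whose Hecke eigenvalues lift those of $\rhobar$ has a RACSDC base change. Both operations preserve the weight, the components at split places, and the property of being unramified at an inert place. For $F^+\neq\Q$ see \cite[Corollaire 5.3, Th\'eor\`eme 5.4]{Lab}. The general case follows from \cite{Mok,KMSW}; see \cite[\S1.14]{HD} for the removal of the hypotheses on which those papers depended.

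Put $K_p=\prod_{v|p}\GL_n(\cO_{F_v})$. Let $K\subset K_p$ be the principal congruence subgroup of level $p^m$, for a fixed large $m$, and let $\Lambda=\cO[[K]]$. Fix a tame level $U^p$ that is hyperspecial outside $S$, and a character $\chi$ of $\prod_{v\in\Sigma}U_v$ of $p$-power order. Outside \S\ref{sec:bc} the reader may take $\chi=1$.

Let $M$ be the completed homology of $G$ of tame type $(U^p,\chi)$, localized at the maximal ideal attached to $\rhobar$, and assume $M\ne0$. As $K$ is torsion free, $M$ is finite free over $\Lambda$. The big Hecke algebra $\T\subset\mathrm{End}_\Lambda(M)$ is a quotient of $R^{\pol}$ \cite[\S3.4]{CHT}.

If $V$ is an irreducible algebraic representation of $K_p$, viewed as a right module, then $V\otimes_\Lambda M$ and $V\otimes_{\cO[[K_p]]}M$ are dual to spaces of classical automorphic forms. So $\T$ acts semisimply on them. Now $M$ embeds in a free $\cO[[K_p]]$-module, and $\cO[[K_p]]$ acts faithfully on the sum of the $V$. Hence $\T$ is reduced and $\cO$-flat, and \emph{the automorphic points of level prime to $p$ are Zariski dense in $\Spec\T$}.

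For a finitely generated $\Lambda$-module $N$, let $\dim N$ be the degree of growth of $\ell(N/\fm_\Lambda^tN)$. Thus $\dim\Lambda=h+1$. We recall three standard facts (see \cite{Ven} and \cite[Appendix A]{GN}).
\begin{enumerate}
\item[(D1)] Dimension and multiplicity behave in exact sequences as they do over a commutative ring.
\item[(D2)] If $N$ is a module over $A[[K]]$, with $A$ complete Noetherian local, and $J\subseteq\fm_A$ has $b$ generators, then $\dim N\le\dim N/JN+b$.
\item[(D3)] If $N$ has projective dimension at most $i$, then its nonzero submodules have dimension at least $h+1-i$.
\end{enumerate}

\subsection{Pencils of nilpotent matrices}
Let $\Omega$ be a finitely generated field over $\Fbar_p$. A pair $X,Y\in\gl_n(\Omega)$ is a \emph{nilpotent pencil} if all linear combinations of $X$ and $Y$ are nilpotent. For nilpotent $X$, put $o(X)=\dim[\gl_n,X]\le n(n-1)$. This depends only on the Jordan type. The following lemma is modelled on the isotropy of the global nilpotent cone \cite{Gin}.

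\begin{lem}\label{lem:pencil}
Let $(X,Y)$ be a nilpotent pencil. The space of matrices $\partial X$, where $\partial$ runs over the derivations of $\Omega$ with $\partial Y=0$, has dimension at most $\frac12\bigl(o(X)-o(Y)+n(n-1)\bigr)$.
\end{lem}

\begin{proof}
Write a nilpotent matrix $\Phi$ as $gNg^{-1}$ with $N$ strictly upper triangular, and put $\vartheta(\Phi)=\tr(Ng^{-1}\mathrm dg)\in\Omega^1_{\Omega}$. This does not depend on $g$. Indeed, let $gk$ be another choice, and write $k=bwb'$ by the Bruhat decomposition. The two forms differ by
\[ \tr(N\,\mathrm db\,b^{-1})+\tr(k^{-1}Nk\,b'^{-1}\mathrm db')=0. \]

Taking $N$ in Jordan form shows two things. First, $\partial\Phi\in[\gl_n,\Phi]$ for every derivation $\partial$. Second, $\mathrm d\vartheta(\Phi)$ is the pullback under $\partial\mapsto\partial\Phi$ of the symplectic form $\omega_\Phi([a,\Phi],[a',\Phi])=-\tr(\Phi[a,a'])$ on $[\gl_n,\Phi]$.

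Apply the construction to $X+zY$ over $\Omega(z)$, with $\mathrm dz=0$. A triangularizing flag extends over $\mathbb P^1_\Omega$, so $g$ can be chosen invertible at any given point. Hence $\vartheta(X+zY)$ is a polynomial in $z$ of degree at most one. Evaluating at $0$, $1$ and $\infty$ gives $\vartheta(X+Y)=\vartheta(X)+\vartheta(Y)$. Therefore the space $I$ of all triples $(\partial X,\partial Y,\partial(X+Y))$ is isotropic for $\omega_X+\omega_Y-\omega_{X+Y}$, and
\[ \dim I\le\tfrac12\bigl(o(X)+o(Y)+o(X+Y)\bigr). \]

We may adjoin a generic element of $\GL_n$ to $\Omega$ and conjugate $X$ and $Y$ by it, since this does not shrink the space to be bounded. Then $I\to[\gl_n,Y]$ is surjective, and its kernel is that space.
\end{proof}

\begin{cor}\label{cor:chain}
Let $Z\subseteq\gl_n^e$ be a subvariety over $\Fbar_p$, with coordinates $Y_i$ indexed by $i\in\Z/e$. Let $Y_i'$ be either $Y_i$ or its entrywise $p$th power, with the latter for at least one $i$. If every $(Y_i,Y'_{i+1})$ is a nilpotent pencil on $Z$, then $\dim Z\le e\,n(n-1)/2$.
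\end{cor}

\begin{proof}
We may assume that $Z$ is irreducible and that $Y_1'$ is a $p$th power. All derivations of the function field kill $Y_1'$. Impose in turn $\partial Y_e=0,\dots,\partial Y_1=0$, after which $\partial=0$. By Lemma \ref{lem:pencil}, the condition on $Y_i$ lowers the dimension of the space of derivations by at most $\frac12(o(Y_i)-o(Y_{i+1})+n(n-1))$. Sum over $i$.
\end{proof}

\subsection{The dimension bound}

\begin{prop}\label{prop:gk}
Any $\T[[K]]$-subquotient of $M^k$ that is killed by a power of $\fm^{\ps}$ has dimension at most $\delta$.
\end{prop}

\begin{proof}
By the Artin--Rees lemma and (D1), it suffices to treat $M/\fm^{\ps}M$. Choose a surjection $\cO[[u_1,\dots,u_s]]\to R^{\ps}$, and put $\mathcal A=\Lambda[[u_1,\dots,u_s]]$. A $\Lambda$-basis $m_1,\dots,m_r$ of $M$ gives a presentation $M=\mathcal A^r/N$. Let $\mathbf e_i$ be the standard basis of $\mathcal A^r$.

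\emph{Step 1: valuations.} Let $v|p$ have ramification index $e$, uniformizer $\varpi_v$ and residue field $k_v$. Let $(a_k)$ be a $\Z_p$-basis of $W(k_v)$. The elements $\exp(p^ma_k\varpi_v^jE_{ab})$, with $0\le j<e$ and $v$ varying, form an ordered basis $g_1,\dots,g_h$ of $K$. Give such an element a rational weight $w_j$, so close to $p^{j/e}$ that the sequence defined by $w_{j+el}=p^lw_j$ is increasing and strictly convex. As $m$ is large, these weights define a $p$-valuation $w$ on $K$ with $w([g,g'])>w(g)+w(g')$.

Put $b_i=g_i-1$, and let $w(\alpha)$ be the total weight of the ordered monomial $b^\alpha$. For $0<\eta,t<1$ define
\[ \val\Bigl(\sum c_{\beta\alpha}u^\beta b^\alpha\Bigr)=\min\bigl(v_p(c_{\beta\alpha})+\eta|\beta|+t\,w(\alpha)\bigr). \]This is a multiplicative valuation on $\mathcal A[1/p]$. Its graded ring is the commutative ring $\F[\varepsilon^{\pm1}][u,X_1,\dots,X_h]$, where $\varepsilon$ and $X_i$ are the symbols of $\varpi$ and $b_i$ \cite[\S4]{ST}.

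\emph{Step 2: symbols of relations.} For $f\in\mathcal A^r$ not divisible by $\varpi$, let $\mathrm{in}(f)\in\F[u,X]^r$ be the sum of the terms of $f\bmod\varpi$ for which $(|\beta|,w(\alpha))$ is lexicographically least. This is the symbol of $f$ when $\eta$ is small and $t$ is small in terms of $\eta$. So the $\mathrm{in}(f)$ with $f\in N$ span a bigraded submodule $\mathcal I\subseteq\F[u,X]^r$. Choose finitely many $f_i\in N$ whose initial forms generate $\mathcal I$. Fix $\eta$ such that $\mathrm{in}(f_i)$ is the symbol of $f_i$ for all $i$ and all small $t$.

We claim that for such $t$ \emph{the symbol of every element of $N$ lies in $\mathcal I[\varepsilon]$}. Choose a set $\mathcal B$ of monomials forming a basis of $\F[u,X]^r/\mathcal I$. No nonzero element of $N$ is supported on $\mathcal B$. Otherwise, as $M$ is $\cO$-flat, we could take it to be nonzero modulo $\varpi$, and its initial form would give a contradiction.

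Given $f\in N$, write its symbol as $y+y'$, with $y\in\mathcal I[\varepsilon]$ and $y'$ supported on $\mathcal B$. Lift $y$ to a combination of the $f_i$, lift $y'$ to an element supported on $\mathcal B$, subtract both from $f$, and repeat. The process converges because the values of $\val$ on $\mathcal A$ are discrete. It gives $f=f'+f''$ with $f'\in N$ and $f''$ supported on $\mathcal B$, where $f''\neq0$ if $y'\ne0$. But $f''\in N$, so $y'=0$. This proves the claim.

\emph{Step 3: Casimir relations.} Fix $v$ and $\tau:F_v\to E$. Let $z$ be a central element of the enveloping algebra of the $\tau$-factor $\gl_n(E)$ of $\mathrm{Lie}(K)\otimes E$. It acts on an irreducible algebraic representation $V$ by a scalar $z_V$, which is a symmetric polynomial in the corresponding $\tau$-Hodge--Tate weights. By Proposition \ref{prop:local}(5), this polynomial defines a function on $(\Spf R^{\ps})^{\mathrm{rig}}$. Lift it to a series $\xi=\sum\xi_\beta u^\beta$ converging on the open unit polydisc. By semisimplicity and local-global compatibility, $\xi$ acts on $V\otimes_\Lambda M$ as $z_V$.

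Write $u^\beta m_i=\sum_jc_{\beta,ij}m_j$ with $c_{\beta,ij}\in\Lambda$. There is an integer $a$ such that $c_{\beta,ij}\in\fm_\Lambda^{\lfloor|\beta|/a\rfloor}$ for all $\beta$. So $c_{ij}=\sum_\beta\xi_\beta c_{\beta,ij}$ converges for every $t$, and is a locally analytic distribution on $K$. The distributions $c_{ii}-z$, and $c_{ij}$ for $i\neq j$, kill every $V$. They thus vanish on polynomial functions, which are dense in the locally analytic functions, and so they are zero.

Truncating $\xi$ now exhibits $(z-\xi)\mathbf e_i$ as a limit of elements of $N[1/p]$. By Step 2, its symbol lies in $\mathcal I[\varepsilon^{\pm1}]$. Note that $\val(\xi)$ does not depend on $t$.

\emph{Step 4: Casimir symbols.} The trace dual of the basis $a_k\varpi_v^j$ of $F_v$ has the form $a_k^*c_j$, where $(a_k^*)$ is a basis of $W(k_v)$. Euler's formula for the dual basis, applied to the Eisenstein polynomial of $\varpi_v$, gives $v_p(c_j)=v_p(c_0)-j/e$. The $\tau$-component of $p^mE_{ab}$ is
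\[ \Theta_{ab}=\sum_{k,j}\tau(a_k^*c_j)\log(1+b_{k,j,ab}). \]
Only the terms $b^{p^l}/p^l$ of the logarithm can have least valuation. The term indexed by $(j,l)$ has valuation $v_p(c_0)+tw_i-i/e$, where $i=j+el$. Take $i$ large and $t=1/(e(w_{i+1}-w_i))$. By convexity the minimum is attained exactly at $i$ and $i+1$. As $i\to\infty$ we have $t\to0$, while $tw_i$ stays bounded, so the minimum tends to $-\infty$.

For $\sigma:k_v\to\F$, let $Y_{\sigma,j}$ be the matrix with entries $\sum_k\sigma(a_k^*)X_{k,j,ab}$. The entries of all these matrices form a system of linear coordinates on $\Spec\F[X]$. The symbol of the matrix $\Theta$ is $\gamma_iZ_i+\gamma_{i+1}Z_{i+1}$. Here $\gamma_i$ and $\gamma_{i+1}$ are monomials in $\varepsilon$ of different degrees, and $Z_{j+el}$ is the entrywise $p^l$th power of $Y_{\sigma,j}$, where $\sigma^{p^l}$ is the reduction of $\tau$.

Let $z$ be the symmetrization of a nonleading coefficient of the characteristic polynomial of $\Theta$. For large $i$, both $\xi$ and the terms of lower degree that arise on reordering $z$ are negligible. So the symbol of $z-\xi$ is the same coefficient for $\gamma_iZ_i+\gamma_{i+1}Z_{i+1}$.

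The part of $\F[u,X]^r/\mathcal I$ of degree $0$ in $u$ is the graded module of $M/\fm^{\ps}M$ for the weights $w$. Its support has dimension $\dim M/\fm^{\ps}M$. By Step 3, the matrix $\gamma_iZ_i+\gamma_{i+1}Z_{i+1}$ is nilpotent on this support for every $\varepsilon\in\Fbar_p^\times$. Let $i$ and $\tau$ vary, and extract $p$-power roots. We find that
\[ (Y_{\sigma,j},Y_{\sigma,j+1})\quad(0\le j<e-1)\qquad\text{and}\qquad\bigl(Y_{\sigma,e-1},Y_{\sigma^{1/p},0}^{(p)}\bigr) \]
are nilpotent pencils there, where $(p)$ denotes the entrywise $p$th power. For each $v$ these form one cycle of length $[F_v:\Q_p]$. Corollary \ref{cor:chain} finishes the proof.
\end{proof}

\subsection{Large image}

\begin{defn}
Let $\fp$ be a prime of $\T$ with residue field $\kappa$, and let $\rho$ be the associated representation of $G_F$ over $\overline\kappa$. Let $H$ be the Zariski closure of $\overline\kappa^\times\rho(G_F)$. We call $\fp$ \emph{large} if $H^\circ$ acts irreducibly, its weights have multiplicity one, and $H/H^\circ$ is a $2$-group.
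\end{defn}

\begin{prop}\label{prop:large}
Put $A=\T/\fp$. Suppose $M$ has a subquotient $N$ that is a torsion free $A$-module with $\dim N\ge h$. Then $\fp$ is large.
\end{prop}

\begin{proof}
Let $A'\supseteq A$ be a finite extension of domains, and let $J\subseteq\fm_{A'}$ have $b$ generators. Since $N$ embeds in $N\otimes_AA'$, (D2) and Proposition \ref{prop:gk} show that
\begin{equation}\label{eq:count}
\fm^{\ps}A'\subseteq\sqrt J\quad\Longrightarrow\quad b\ge h-\delta=D.
\end{equation}
The hypothesis holds if $\varpi\in J$ and, at each point of $V(J)$, all elements of $\rho(G_v)$ with $v|p$ have eigenvalues in $\Fbar_p$. We show that a small image would contradict \eqref{eq:count}.

\emph{The representation $\rho$ is not induced.} Suppose $\rho=\mathrm{Ind}_{F'}^F\tau$ with $[F':F]=k\ge2$, and put $n'=n/k$. The pseudocharacter of $\tau$ is continuous with values in some $A'$. Let $\tau^0$ be the twist of $\tau$ with Teichm\"uller determinant. Let $u$ run over the places of $F'$ above the chosen $p$-adic places of $F$. Their local degrees sum to $kd$.

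Let $J$ be generated by $\varpi$, by $kd$ elements forcing $\det\tau$ to have finite order on the inertia groups $I_u$, and by $kd(n'^2-1)$ elements forcing the pseudocharacters of the $\tau^0|_{G_u}$ to be constant. The last exist by Proposition \ref{prop:local}(4).

At a point of $V(J)$, the eigenvalues of $\rho$ on inertia lie in $\Fbar_p$ at the chosen places. By the polarization, the same holds at all places above $p$. Class field theory then shows that $\det\tau$ has finite order at this point, so the eigenvalues of $\rho(G_v)$ lie in $\Fbar_p$. Thus \eqref{eq:count} gives $D\le1+dn^2/k\le 1+dn^2/2$, contradicting $nd>2$.

\emph{A general bound.} Let $\rho^0=\rho\otimes\Psi^{-1}$, which has constant determinant. For $v|p$, the group $G_v$ is topologically generated by $d_v+2$ elements, where $d_v=[F_v:\Q_p]$ \cite[(7.4.1)]{NSW}. Evaluate the conjugation invariants of $\GL_n^{d_v+2}$ on their images under $\rho^0$, for all $v|p$. The values generate a finitely generated $\cO$-subalgebra of $A$. Let $t$ be its transcendence degree over the image of $\cO$. Let $J$ be generated by a system of parameters of this subalgebra at the prime below $\fm_A$, and by $d$ elements making $\Psi$ of finite order. Then \eqref{eq:count} gives
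\begin{equation}\label{eq:t}
D\le1+d+t.
\end{equation}

\emph{The group $H^\circ$ is irreducible.} As $\rho$ is irreducible and not induced, $H^\circ$ acts isotypically, with constituents of some dimension $n'$. So $H\subseteq\GL_{n'}\otimes\GL_{n/n'}$, and its image in $\mathrm{PGL}_{n/n'}$ is finite and irreducible. After conjugation this finite group is defined over $\Fbar_p$ or $\Qbar_p$. Hence
\[ t\le\sum_{v|p}(d_v+1)(n'^2-1)\le2d(n'^2-1). \]
This contradicts \eqref{eq:t} if $n'\le n/2$.

\emph{Weights and components.} The derived group $H^{\der}$ of $H^\circ$ acts by a tensor product of irreducible representations of its simple factors, and $H/H^\circ$ embeds in its outer automorphism group. If $\fp$ is not large, there is therefore a normal subgroup $H'\subseteq H^{\der}$, acting on a tensor factor of some dimension $n'$, of one of three kinds:
\begin{enumerate}
\item[(i)] $H'$ is simple and has a weight of multiplicity greater than one;
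\item[(ii)] $H'$ is a product of three simple factors acting in the same dimension $a\ge2$;
\item[(iii)] $H'$ has type $D_4$ and its highest weight is fixed by triality.
\end{enumerate}
We check that $n'\ge8$ and $\dim H'\le n'^2/6$ in each case. In (ii), $3(a^2-1)\le a^6/6$. In (iii), the Weyl orbit of the highest weight has at least $24$ elements.

In (i), $H'$ is not of type $A_1$, so $\dim H'\ge8$, and the claim is clear if $n'\ge\dim H'$. The irreducible modules with $n'<\dim H'$ are listed in \cite{Lub}. In characteristic other than $2$, those with a multiple weight are, up to twist, constituents of the adjoint module, of the exterior square of the standard module in type $C_l$ with $l\ge3$, or of the $26$-dimensional module of $F_4$. These satisfy $n'\ge13$ and $\dim H'\le n'^2/6$.

It follows that $\dim H^{\der}\le n'^2/6+(n/n')^2-1\le n^2/6$. After conjugation, $H^\circ$ and its normalizer, in which it has finite index, are defined over $\Fbar_p$ or $\Qbar_p$. So $t\le\sum_{v|p}(d_v+2)\dim H^{\der}\le dn^2/2$. Now \eqref{eq:t} gives $dn/2\le1+d$, contradicting $n\ge8$.
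\end{proof}

\section{Patching at a large prime}\label{sec:patch}

Throughout this section $\fp$ is a large prime of $\T$. Put $A=\T/\fp$, with fraction field $\kappa$, and let $r$ and $\rho$ be the associated representations over $A$.

\subsection{Taylor--Wiles primes}
Let $W=(\ad r)(1)$ and $G_\infty=\Gal(F_S/F(\zeta_{p^\infty}))$. The use of traces to detect cocycles in the next proof is in the spirit of \cite{Tho22}.

\begin{lem}\label{lem:tw}
There are $\sigma_1,\dots,\sigma_q\in G_\infty$, with each $\rho(\sigma_i)$ regular semisimple over $\kappa$, such that the kernel of
\[ H^1(G_{F^+,S},W)\otimes\kappa\longrightarrow\bigoplus_iW_\kappa/(\sigma_i-1)W_\kappa \]
has dimension at most $\dim H^0(G_{F^+,S},W_\kappa)$.
\end{lem}

\begin{proof}
The source is finite dimensional. So it suffices to bound the space of classes $\phi$ such that $\phi(\sigma)\in(\sigma-1)W_\kappa$ for all $\sigma\in G_\infty$ with $\rho(\sigma)$ regular semisimple. For such $\sigma$ we have $\tr\phi(\sigma)=0$ and $\tr(\phi(\sigma)\rho(\sigma))=0$.

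Choose a normal subgroup $G'\subseteq G_\infty$ of finite index such that $(\phi,\rho)(G')$ has connected Zariski closure in $\gl_n\rtimes\GL_n$. Since $G_{F,S}/G_\infty$ is abelian, the closure of $\rho(G')$ contains $H^{\der}$. So $\rho|_{G'}$ is absolutely irreducible and contains regular semisimple elements. By density, $\tr(\phi\rho)$ vanishes on all of $G'$. The first order deformation of $\rho|_{G'}$ defined by $\phi$ thus has constant trace, and is trivial by \cite[Th\'eor\`eme 1]{Car}.

After subtracting a coboundary, $\phi$ vanishes on $G'$, and $\phi|_{G_\infty}$ is a homomorphism to the scalars. As $p\nmid n$, it vanishes on regular semisimple elements. Each coset of $G'$ in $G_\infty\cap\rho^{-1}(H^\circ)$ contains such an element, and $H/H^\circ$ is a $2$-group. Hence $\phi|_{G_\infty}=0$.

Thus $\phi$ is inflated from $\Gal(F(\zeta_{p^\infty})/F^+)$. This group is the product of $\Z_p$ and a finite group of order prime to $p$, so its $H^1$ and $H^0$ on $W_\kappa^{G_\infty}$ have the same dimension.
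\end{proof}

For each $N\ge1$, choose a set $Q_N$ of $q$ places of $F^+$ outside $S$ that split completely in $F(\zeta_{p^N})$. We require that, under the universal deformation, Frobenius elements at these places agree with $\sigma_1,\dots,\sigma_q$ modulo $\fm_{R^{\pol}}^N$. Put
\[ \nu=nq+n^2|S|,\qquad g=nq-\delta. \]

Let $R_N$ be the base change to $R^{\loc}$ of the polarized deformation ring for $S\cup Q_N$, framed at $S$. No condition is imposed at $Q_N$. Choosing universal lifts compatibly, we get surjections $R_N\to R^{\pol}\otimes R^{\loc}$ that kill the $n^2|S|$ framing variables.

The embedding dimension of $R_N$ is bounded. So there are surjections $P=R^{\loc}[[x_1,\dots,x_k]]\to R_N$, with $k\ge\nu$, whose composites with the maps to $R^{\pol}\otimes R^{\loc}$ do not depend on $N$. We arrange that $x_1,\dots,x_\nu$ map to the framing variables and to the nonleading coefficients of the characteristic polynomials of the $\gamma_w-1$. Here $\gamma_w$ is the image of a generator of tame inertia at $w\in Q_N$.

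Fix a nonprincipal ultrafilter on the set of $N$, and let $P^*$ be the ultrapower of $P$. Since $P$ is compact, there is a limit map $P^*\to P$. Let $\mathcal J$ be its kernel. Then $\mathcal J=\mathcal J^2$, because a high power of $\fm_P$ lies in the ideal generated by high powers of a fixed set of generators. Let $R_\infty$ be the quotient of $P$ by the limits of all sequences $f_N\in\ker(P\to R_N)$. For each $j$ we have $R_\infty/\fm^j=R_N/\fm^j$ for almost all $N$. We also write $\fp$ for the preimages of $\fp$ in $P$ and $R_\infty$, and we let $B$ be the completed local ring of $R_\infty$ at $\fp$.

\begin{prop}\label{prop:ring}
The kernel of $P\to R_\infty$ contains elements $f_1,\dots,f_{k-g}$ whose Jacobian matrix has rank $k-g$ modulo $\fp$. Consequently
\[ \dim B\le\nu+1+D-\dim A. \]
\end{prop}

\begin{proof}
Let $\Omega$ be the module of continuous differentials of $R_\infty/R^{\loc}$, tensored with $A$. We must show that it has rank at most $g$. The inequality then follows from Lemma \ref{lem:jac}.

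Put $A_j=A/\fm_A^j$ and $W_j=W\otimes A_j$. For almost all $N$, the Pontryagin dual of $\Omega\otimes A_j$ is the module of continuous $R^{\loc}$-derivations $R_N\to A_j^\vee$. Its length is
\[ \ell(\mathrm{Sel})+\sum_{v\in S}\ell\,H^0(G_v,\ad r\otimes A_j^\vee)-\ell\,H^0(G_{F^+},\ad r\otimes A_j^\vee). \]
Here $\mathrm{Sel}$ consists of the classes that are trivial at $S$ and unramified outside $S\cup Q_N$. The Greenberg--Wiles formula, oddness, and local duality at $Q_N$ turn this into
\[ \ell(\Omega\otimes A_j)=\ell(\mathrm{Sel}_j^\perp)-\ell\,H^0(G_{F^+,S},W_j)+\sum_i\ell(W_j^{\sigma_i})-\delta\,\ell(A_j), \]
where $\mathrm{Sel}_j^\perp$ is the kernel of $H^1(G_{F^+,S},W_j)\to\bigoplus_iW_j/(\sigma_i-1)W_j$.

If $C$ is a bounded complex of finite free $A$-modules, then $\ell\,H^i(C\otimes A_j)/\ell(A_j)$ tends to $\dim_\kappa H^i(C\otimes\kappa)$. This follows from the theory of Hilbert--Samuel multiplicities, applied to the cokernels of the differentials. Use it for the perfect complex $R\Gamma(G_{F^+,S},W)$, for the complexes $\sigma_i-1:W\to W$, and for the cone of the restriction map from the first to the sum of the others. Each $W_\kappa^{\sigma_i}$ has dimension $n$. Dividing by $\ell(A_j)$ and using Lemma \ref{lem:tw}, we get $\dim_\kappa\Omega\otimes\kappa\le nq-\delta$.
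\end{proof}

\subsection{The patched module}
Write $\widehat\T_\fp$ for the completed local ring of $\T$ at $\fp$. It is a quotient of $B$.

\begin{prop}\label{prop:module}
There is a $B$-module $\cM$ on which $x_1,\dots,x_\nu$ is a regular sequence, and such that $\cM/(x_1,\dots,x_\nu)\cM$ has a finite nonempty filtration with graded pieces $M\otimes_\T\widehat\T_\fp$.
\end{prop}

\begin{proof}
We adapt the ultraproduct construction of \cite{Pan,NT}. The product of the Iwahori subgroups at $Q_N$ has a quotient $\Delta_N=(\Z/p^N)^{nq}$. Take completed homology with level the kernel of this quotient map, localize it at $\rhobar$ using only Hecke operators away from $S\cup Q_N$, and adjoin the framing variables. Call the result $M_N$. It is an $R_N$-module, and it is finite free over $\Lambda[\Delta_N]$ with the framing variables adjoined. Its rank need not be bounded.

The ring $S_\infty=\cO[[y_1,\dots,y_\nu]]$ acts on $M_N$ through $\Delta_N$ and the framing variables. Put $\fa=(y_1,\dots,y_\nu)$. By local-global compatibility at $Q_N$, each of $x_1,\dots,x_\nu$ acts as a fixed element of $S_\infty$. This element is either a framing variable or, up to sign, an elementary symmetric function of the $n$ variables belonging to one place of $Q_N$. These elements form a regular sequence in $S_\infty$, and the quotient by them is a finite successive extension of copies of $S_\infty/\fa$.

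Let $\mathfrak n$ be the maximal ideal of $S_\infty[[K]]$. Let $M_\infty$ be the inverse limit over $j$ of the ultraproducts over $N$ of the $M_N/\mathfrak n^jM_N$. It is the completion of a free $S_\infty[[K]]$-module, so it is flat over $S_\infty$. The ring $P^*$ acts on it. The quotient $M^{\mathrm{Iw}}=M_\infty/\fa M_\infty$ arises in the same way from Iwahori level at $Q_N$. The same construction at hyperspecial level gives back $M$, with $P^*$ acting through the limit map.

The norms of the places in $Q_N$ tend to $1$ in $\Z_p$. By the Bernstein presentation, the Iwahori--Hecke algebras therefore act on $M^{\mathrm{Iw}}$ through $\mathcal H\rtimes\mathfrak W$, where $\mathcal H=\cO[\Z^{nq}]$ and $\mathfrak W=(S_n)^q$. Change of level gives maps $\alpha:M\to M^{\mathrm{Iw}}$ and $\beta:M^{\mathrm{Iw}}\to M$ that are linear over $P^*$ and $\mathcal H^{\mathfrak W}$. The image of $\alpha$ is fixed by $\mathfrak W$, and
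\[ \alpha\beta=\sum_{w\in\mathfrak W}w,\qquad\beta\theta\alpha=\sum_{w\in\mathfrak W}w(\theta)\quad\text{for }\theta\in\mathcal H \]
(compare \cite[\S3]{NT}).

The ring $\mathcal H^{\mathfrak W}$ acts through the coefficients of the characteristic polynomials of Frobenius at $Q_N$. In particular the discriminant acts as an element of $P^*$ whose limit maps to $\prod_i\mathrm{disc}\,\rho(\sigma_i)\ne0$ in $A$. This element lies outside the preimage $\fp^*\subset P^*$ of $\fp$. Once the discriminant is inverted, $\mathcal H$ is Galois over $\mathcal H^{\mathfrak W}$, and so contains an element of trace $1$. The two identities then show that $\alpha$ identifies $M_\fp$ with the $\mathfrak W$-invariants of $M^{\mathrm{Iw}}_{\fp^*}$. Galois descent gives an isomorphism of $P^*$-modules
\[ M^{\mathrm{Iw}}_{\fp^*}\cong\mathcal H\otimes_{\mathcal H^{\mathfrak W}}M_\fp\cong M_\fp^{\oplus|\mathfrak W|}. \]

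Thus $\mathcal J$ kills $M^{\mathrm{Iw}}_{\fp^*}$. As $\mathcal J=\mathcal J^2$, it kills every $(M_\infty/\fa^jM_\infty)_{\fp^*}$, so these are $(R_\infty)_\fp$-modules. They form a compatible system of flat $S_\infty/\fa^j$-modules. Their inverse limit $M'$ is therefore flat over $S_\infty$, with $M'/\fa M'=M^{\mathrm{Iw}}_{\fp^*}$. Take $\cM=M'\otimes_{(R_\infty)_\fp}B$.
\end{proof}

\begin{rmk}\label{rmk:chi}
The construction shows that an element of $R^{\loc}$ that kills every $M_N$ kills $\cM$. Also, if $\fp$ occurs for two choices of $\chi$, we may use the same ring $B$ for both, and the two modules $\cM$ are then isomorphic modulo $\varpi$.
\end{rmk}

\section{Polarized deformation rings and automorphic points}\label{sec:main}

\subsection{The Hecke algebra in codimension at most one}

\begin{prop}\label{prop:T}
\begin{enumerate}
\item The ring $\T$ is equidimensional of dimension $1+D$.
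\item Every system of parameters of $\T$ is $M$-regular, and $M$ has a quotient that is a finitely generated faithful $\T$-module.
\item Every prime of $\T$ of height at most one is large.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N$ be a finitely generated $\T[[K]]$-module, and let $\fp$ be minimal among the primes with $N_\fp\ne0$. Then $N$ has a nonzero submodule that is a torsion free $\T/\fp$-module. Indeed, we may multiply $N[\fp]$ by an element outside $\fp$ that kills its torsion.

Apply this to $M$ and a minimal prime $\fp$ of $\T$. By (D3) the submodule has dimension $h+1$. So $\fp$ is large by Proposition \ref{prop:large}, and $\dim\T/\fp\ge1+D$ by (D2) and Proposition \ref{prop:gk}. Proposition \ref{prop:ring} now gives $\dim B\le\nu$. By Proposition \ref{prop:module} and Lemma \ref{lem:solid} equality holds, so $\dim\T/\fp=1+D$. This proves (1).

Let $a_0,\dots,a_D$ be a system of parameters, and put $N_i=M/(a_0,\dots,a_{i-1})M$. Then $\dim N_i\le h+1-i$ by (D2) and Proposition \ref{prop:gk}. Suppose $a_0,\dots,a_{i-1}$ is $M$-regular, so that $N_i$ has projective dimension at most $i$. The cokernel of $a_i$ on $N_i$ has dimension less than $h+1-i$. By (D1) so does the kernel, which is then zero by (D3). Thus the sequence is regular. Since $M$ is faithful and $\fm_\T$-adically separated, Lemma \ref{lem:solid} gives the rest of (2).

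Finally, let $\fp$ have height one, and take $a_0\in\fp$. By (2), $(M/a_0M)_\fp\ne0$. So $M/a_0M$ has a nonzero submodule that is torsion free over $\T/\fp$. It has dimension $h$ by (D3), and Proposition \ref{prop:large} applies.
\end{proof}

\begin{cor}\label{cor:Y}
Let $\fp\subset\T$ have height one, and let $B$ and $\cM$ be as in \S\ref{sec:patch}. Then $\cY=\fs\cM$ is a union of $(\nu+1)$-dimensional irreducible components of $\Spec B$, and as sets
\[ \cY\cap V(x_1,\dots,x_\nu)=\Spec\widehat\T_\fp,\qquad\cY\cap V(\varpi)=\fs(\cM/\varpi\cM). \]
\end{cor}

\begin{proof}
We have $\dim B\le\nu+1$. Let $a\in B$ lift an element of $\fp$ that lies in no minimal prime of $\T$. Then $x_1,\dots,x_\nu,a$ satisfies the hypotheses of Lemma \ref{lem:solid}. The module $\cM/(x_1,\dots,x_\nu)\cM$ is killed by a power of $\ker(B\to\widehat\T_\fp)$. By Proposition \ref{prop:T}(2), it surjects onto a finitely generated faithful $\widehat\T_\fp$-module. So its formal support is $\Spec\widehat\T_\fp$.
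\end{proof}

\subsection{The main theorems}\label{sec:mainthm}
Let $\cZ$ be an irreducible component of $\Spec R_\Sigma$ that contains the image of some irreducible component of $\Spec\T$. Let $\Spec\widetilde R$ be the normalization of $\cZ$. The ring $\widetilde R$ is a complete local domain of dimension $1+n^2|\Sigma|$. Put
\[ X=\Spec(R^{\pol}\otimes_{R_\Sigma}\widetilde R). \]
By Lemma \ref{lem:pres}, Theorem \ref{thm:conn} applies to $X$ with $a-b=1+D$.

Call an irreducible component of $X$ \emph{automorphic} if it maps into $\Spec\T$. It then has dimension $1+D$ and maps onto a component of $\Spec\T$. By assumption there is at least one.

For a tuple $\psi=(\psi_v)_{v|p}$ as in Proposition \ref{prop:local}(2), let $\cN^\psi$ be the completed tensor product of $\widetilde R$ and the $R_v^{\psi_v}$. Let $X^\psi\subseteq X$ be the corresponding closed subscheme. The ring $\cN^\psi$ is obtained from $\widetilde R$ by successive flat local extensions with geometrically normal closed fibres, so it is normal \cite[\S7.5]{EGA}. It is finite over $R^{\loc}$, of dimension $1+n^2|S|+h$.

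\begin{prop}\label{prop:cross}
Let $\cC'\subseteq X^\psi$ be an automorphic component, and let $z\in\cC'$ be a point whose closure has dimension $D$. Let $\fp\subset\T$ be the image of $z$, and let $\widetilde B$ be the local factor of $B\otimes_{R^{\loc}}\cN^\psi$ at $z$. Then $\widetilde B$ is flat over $\cN^\psi$, and $\Spec\widetilde B$ maps into $\cY$. Every irreducible component of $X$ that lies in $X^\psi$ and contains $z$ is automorphic.
\end{prop}

\begin{proof}
By Proposition \ref{prop:ring} and Lemma \ref{lem:jac}, $\widetilde B$ is a quotient of a domain $C$ that is flat over $\cN^\psi$ and has dimension at most $\nu+1$. The completed local ring of $X^\psi$ at $z$ is a quotient of $\widetilde B$.

Choose a point $\xi$ of this completed local ring above the generic point of $\cC'$. Its image in $\Spec B$ lies in $\Spec\widehat\T_\fp\subseteq\cY$. The image of $\cC'$ in $\Spec\T$ contains automorphic points. By Proposition \ref{prop:local}(3), $\Spec\cN^\psi\to\Spec R^{\loc}$ is therefore an open immersion near the image of $\xi$. So $\Spec\widetilde B\to\Spec B$ is an open immersion near $\xi$.

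Hence the generic point of some component of $\cY$ lifts to $\Spec\widetilde B$. As $\widetilde B$ is finite over $B$, the closure of the lift has dimension $\nu+1$. It follows that $\widetilde B=C$ and that the lift is its generic point. This proves the first two claims.

Now let $\cC\subseteq X^\psi$ be any component through $z$. A point of the completed local ring above its generic point maps into $\cY\cap V(x_1,\dots,x_\nu)=\Spec\widehat\T_\fp$. So $\cC$ is automorphic.
\end{proof}

\begin{lem}\label{lem:twist}
Let $\cC$ and $\cC'$ be irreducible components of $X$ through a point $z$, with $\cC'$ automorphic. After replacing $\cC'$ by another automorphic component through $z$, both lie in the same $X^\psi$.
\end{lem}

\begin{proof}
The $X^\psi$ have disjoint generic fibres and the same special fibre. So we may assume that $z$ has characteristic $p$ and that $\cC$ is $\cO$-flat. The restriction of $\Psi$ to the torsion subgroup of $\Gamma$ is constant on each of $\cC$ and $\cC'$. Extend the ratio of these two characters to a finite order character $\theta$ of $\Gamma$. The determinant of inertia at $\Sigma$ is constant on $\cZ$, and $p\nmid n$, so $\theta$ is unramified outside $p$. Being anticyclotomic of odd order, it is trivial at the nonsplit places.

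Twisting by $\theta$ gives compatible automorphisms of $R^{\pol}$ and $R_\Sigma$. It preserves $\Spec\T$, because it preserves the tame type $(U^p,\chi)$.

On $R_\Sigma$ it is the specialization, at a point $s\equiv0\pmod\varpi$, of an automorphism of $R_\Sigma[[s_v:v\in\Sigma]]$ that is trivial modulo $(s_v)_v$. This automorphism is the universal unramified twist at split places, and conjugation by the scalar $1+s_v$ at the others. It fixes each minimal prime, so it lifts to $\widetilde R[[s_v:v\in\Sigma]]$, where it is again trivial modulo $(s_v)_v$.

Thus $\theta$ acts on $X$, trivially modulo $\varpi$. The translate of $\cC'$ is automorphic and contains $z$. It has the same determinant as $\cC$ on each $\mu_{p^\infty}(F_v)$.
\end{proof}

\begin{thm}\label{thm:main}
The preimage of $\cZ$ in $\Spec R^{\pol}$ is a union of irreducible components of $\Spec\T$.
\end{thm}

\begin{proof}
The scheme $X$ surjects onto this preimage, so we must show that all its components are automorphic. If not, Theorem \ref{thm:conn} gives an automorphic component and a nonautomorphic one that meet in dimension $D$. This contradicts Lemma \ref{lem:twist} and Proposition \ref{prop:cross}.
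\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By descent to $G$, the given automorphic point lies in $\Spec\T$ for a suitable $U^p$. By Proposition \ref{prop:local}(3), $\cZ$ is the only component of $\Spec R_\Sigma$ through its image. So any component of $\Spec\T$ through the point maps into $\cZ$. Now apply Theorem \ref{thm:main}, Proposition \ref{prop:T}(1), and the density statement of \S\ref{sec:setup}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Here $\Spec R_\Sigma$ is irreducible \cite[Lemma 3.3]{BLGHT}, so $\Spec R^{\pol}$ and $\Spec\T$ have the same points. This gives the first assertion. The ring $R^{\pol}$ has a presentation over $\cO$ with at least $D$ more variables than relations \cite[Lemma 5.1.1]{All19}. Having dimension $1+D$, it is a complete intersection. It has no embedded primes, and no minimal prime contains $p$, so it is $\cO$-flat.

The minimal primes of $\T$ are large. So on each component $\rho|_{G_\infty}$ is absolutely irreducible on a dense open set, and hence at some automorphic point $x$ of level prime to $p$. For an automorphic point with this property, $H^1_f(F^+,\ad r_x)=0$ by the main theorem of \cite{Tho22}. The tangent space at $x$ thus injects into $\bigoplus_{v\in S}H^1(G_v,\ad r_x)/H^1_f(G_v,\ad r_x)$. Since the local $H^2$ vanish and the weight is regular, this space has dimension $D$. So $x$ is a regular point. Therefore $R^{\pol}$ is generically reduced, hence reduced, and $R^{\pol}\cong\T$.
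\end{proof}

\begin{cor}\label{cor:fern}
Let $n=3$, let $p$ split completely in $F$, and assume the hypotheses of Theorem \ref{A}. Then the automorphic points of level prime to $p$ are Zariski dense in the rigid analytic generic fibre of $\Spf R^{\pol}$.
\end{cor}

\begin{proof}
Each irreducible component of their closure has dimension at least $6d$ \cite[Theorem A]{Che}. We have just seen that every component of $\Spec R^{\pol}$ contains such a point that is regular. Now apply \cite[Lemma 1.2.4]{All19}.
\end{proof}

\begin{rmk}\label{rmk:level}
Under (a) and (b), the hypothesis of Theorem \ref{B} holds for every $\cZ$. Indeed, $\cZ$ is $\cO$-flat by \cite{DHKM}. Impose $\cZ$ at $\Sigma$, and at $p$ a potentially diagonalizable or ordinary component through the point given by $\pi$. The resulting global ring has dimension at least one \cite[\S\S4--5]{BG}. It is finite over $\cO$ and its $\Qbar_p$-points are automorphic, by \cite[Theorems 5.2.4 and 5.2.5]{All19}.
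\end{rmk}

\subsection{Solvable base change}\label{sec:bc}
We finish by carrying out Taylor's Ihara avoidance argument \cite{Tay} at a large prime. Suppose that every $v\in\Sigma$ splits in $F$ and has norm $1$ modulo $p^n$, and that $\rhobar|_{G_v}$ is trivial. Take $U_v$ to be an Iwahori subgroup for $v\in\Sigma$.

Let $\chi$ be given at each $v\in\Sigma$ by $n$ characters of $k_v^\times$ of $p$-power order. Let $R_\Sigma^\chi$ be the quotient of $R_\Sigma$ on which inertia has the characteristic polynomials prescribed by $\chi$. The ring $R_\Sigma$ acts through $R_\Sigma^\chi$ on the modules $M$ and $M_N$ of type $\chi$. We fix $\chi$ whose $n$ characters at each place are distinct, and use superscripts $\chi$ and $1$ to distinguish the two types. For $E$ large, the following hold by \cite[Proposition 3.1]{Tay}, \cite[\S3]{Tho12} and \cite[Lemma 3.3]{BLGHT}:
\begin{itemize}
\item $R_\Sigma^\chi/\varpi=R_\Sigma^1/\varpi$;
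\item both rings are equidimensional of dimension $1+n^2|\Sigma|$, with generic points of characteristic $0$;
\item $\Spec R_\Sigma^\chi$ is irreducible;
\item each generic point of $\Spec R_\Sigma^1/\varpi$ lies on only one irreducible component of $\Spec R_\Sigma^1$.
\end{itemize}

\begin{thm}\label{thm:unip}
In this situation, if $M^1\ne0$, then $\Spec(R^{\pol}\otimes_{R_\Sigma}R_\Sigma^1)$ and $\Spec\T^1$ have the same points.
\end{thm}

\begin{proof}
Let $\cZ$ be an irreducible component of $\Spec R_\Sigma^1$. By Theorem \ref{thm:main}, it suffices to find a component of $\Spec\T^1$ that maps into $\cZ$.

Since $M^\chi/\varpi=M^1/\varpi$, we have $M^\chi\ne0$. By Theorem \ref{thm:main}, $\Spec\T^\chi$ is the whole preimage of $\Spec R_\Sigma^\chi$. Let $\fp$ be a generic point of the preimage in $\Spec R^{\pol}$ of the special fibre of $\cZ$. Its closure has dimension at least $D$ by Lemma \ref{lem:pres}, so it is a height one prime of $\T^\chi$. By Proposition \ref{prop:T}(2), $(M^\chi/\varpi)_\fp\ne0$, so $\fp$ is also a height one prime of $\T^1$. By Remark \ref{rmk:chi} and Corollary \ref{cor:Y}, the subsets $\cY^\chi$ and $\cY^1$ of $\Spec B$ have the same special fibre.

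Let $\eta$ be a generic point of the special fibre of $\cZ$ that specializes to the image of $\fp$. Form $\widetilde R$ and $X$ from $\Spec R_\Sigma^\chi$. Lift $\eta$ to $\tilde\eta\in\Spec\widetilde R$. By going up, there is a point $z\in X$ above $\fp$ whose image in $\Spec\widetilde R$ is a specialization of $\tilde\eta$. All components of $X$ are automorphic, so Proposition \ref{prop:cross} applies at $z$. By flatness, $\Spec\widetilde B$ has a point above $\tilde\eta$. Hence $\cY^\chi$, and so $\cY^1$, has a point above $\eta$.

A component of $\cY^1$ through this point maps into a component of $\Spec R_\Sigma^1$ containing $\eta$, which must be $\cZ$. Its intersection with $V(x_1,\dots,x_\nu)$ has dimension at least one and lies in $\Spec\widehat\T^1_\fp$. So a minimal prime of $\T^1$ lies above $\cZ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Enlarge $S$ so that $\pi$ is unramified outside $S$. Choose a solvable totally real extension $L^+/F^+$ of even degree such that $L=FL^+$ is linearly disjoint over $F$ from the splitting field of $\rhobar$. Let $S_L$ be the set of places above $S$.

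By prescribing large enough completions above $\Sigma$, we can arrange three further properties. First, the conditions of this subsection hold over $L$. Second, the base change of $\pi$ has Iwahori fixed vectors above $\Sigma$. Third, the universal deformation over the reduced quotient of $R^{\pol}$ becomes unipotently ramified there \cite[Lemma 3.2.2]{All19}. The field $L$ satisfies $(*)$, so Theorem \ref{thm:unip} and the density statement of \S\ref{sec:setup} give the result.
\end{proof}

\end{document}
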